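\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper, margin=2.7cm]{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumerate}
\usepackage{booktabs}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\jap}[1]{\langle#1\rangle}
\newcommand{\one}{\mathbf{1}}
\def\d{\,\mathrm{d}}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\M{\mathcal{M}}
\def\NN{\mathcal{N}}
\def\TT{\mathcal{T}}
\def\II{\mathcal{I}}
\def\hh{\mathsf{h}}
\def\dd{\mathsf{d}}
\def\e{\varepsilon}
\def\f{\varphi}

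\title{Self-similarity and diffusive limits for the nonlinear Boltzmann system with large data: an entropy approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We prove that a finite amount of gas, released in a second gas which
  fills $\R^3$, spreads as a Gaussian. The two gases obey the full
  nonlinear Boltzmann system, for hard spheres or cutoff hard
  potentials and any ratio of molecular masses. The data may be
  arbitrarily large, and only natural moment and entropy bounds are
  imposed on them. For every renormalised solution, the released gas
  approaches the product of a heat kernel and a Maxwellian in $L^1$,
  with a logarithmic rate. The rate is algebraic if a weighted $L^p$
  norm stays bounded. We also obtain a diffusive limit which is uniform
  in time and has an algebraic rate. The only information on the
  surrounding gas used in the proofs is the entropy inequality.
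\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

We consider the behaviour for large times of the Boltzmann system
\begin{subequations}\label{eq:system}
\begin{align}
  \partial_t f+v\cdot\nabla_x f&=Q_{11}(f,f)+Q_{12}(f,F),
  & f(0,\cdot)&=f_0,\label{eq:cloud}\\
  \partial_t F+v\cdot\nabla_x F&=Q_{22}(F,F)+Q_{21}(F,f),
  & F(0,\cdot)&=F_0,\label{eq:background}
\end{align}
\end{subequations}
for $t\ge0$ and $x,v\in\R^3$. The density $f$ describes a \emph{cloud}
of finite total mass. The density $F$ describes a \emph{background} gas
which is at equilibrium at infinity. The collision operators are
\[
  Q_{ij}(\f,\psi)(v)=\int_{\R^3}\int_{\mathbb S^2}B_{ij}
  \big(\f(v')\psi(v_*')-\f(v)\psi(v_*)\big)\d n\d v_*,
\]
where, for molecular masses $m_1=1$ and $m_2=m>0$,
\[
  z=v-v_*,\quad s=z\cdot n,\quad
  v'=v-a_{ij}sn,\quad v_*'=v_*+(2-a_{ij})sn,\quad
  a_{ij}=\frac{2m_j}{m_i+m_j}.
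\]
The following notation and assumptions are used throughout.

\begin{itemize}
\item The kernels $B_{ij}=B_{ji}$ are functions of $|z|$ and $|s|$. We
  write $B=B_{12}$, $a=a_{12}$ and $\jap{z}=(1+|z|^2)^{1/2}$. For some
  $\gamma\in(0,1]$ and $c_B,C_B>0$,
  \begin{equation}\label{eq:kernels}
    c_B|s|\,|z|^{\gamma-1}\le B\le C_B|z|^\gamma,
    \qquad 0\le B_{11},B_{22}\le C_B\jap{z}.
  \end{equation}
  For hard spheres all the kernels are multiples of $|s|$, and
  $\gamma=1$.

\item The equilibria of the two gases are
  $\M(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$ and
  $\NN(v)=m^{3/2}\M(\sqrt m\,v)$. We set
  \[
    g=\frac f\M,\qquad G=\frac F\NN,\qquad
    H(F)=\iint\hh(G)\,\NN\d v\d x,\qquad \hh(y)=y\log y-y+1 .
  \]

\item The data are nonnegative and, for some $K<\infty$,
  \begin{equation}\label{eq:data}
    \iint f_0\big(1+|x|+|v|^2+|\log f_0|\big)\d v\d x+H(F_0)\le K .
  \end{equation}
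  The mass of the cloud is $M_0=\iint f_0\d v\d x$.
\end{itemize}

If one freezes the background at $F=\NN$ and neglects $Q_{11}$, then
\eqref{eq:cloud} becomes the linear Boltzmann equation, with operator
$Lk:=Q_{12}(\M k,\NN)/\M$. Its diffusivity and heat kernel are
\begin{equation}\label{eq:kappa}
  \kappa=\frac13\int v\cdot(-L)^{-1}v\;\M\d v>0,\qquad
  \Gamma_t(x)=(4\pi\kappa t)^{-3/2}e^{-|x|^2/(4\kappa t)} .
\end{equation}
Our main result is that neither simplification is needed to obtain
diffusion: every solution of \eqref{eq:system} satisfies
$f(t)\approx M_0\Gamma_t\M$ for large $t$. We review earlier work
before stating this in Theorem \ref{thm:main}.

\smallskip
For linear kinetic equations, diffusive limits on bounded time
intervals are classical \cite{BSS,DGP}, and rates are available in a
general framework \cite{BM}. In the whole space, decay at the rate of
the heat equation was obtained in \cite{BDMMS}. Ca\~nizo, Mischler and
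Tassi \cite{CMT} recently identified the self-similar profile, and
deduced a uniform-in-time diffusive limit, for linear BGK and
Fokker--Planck type operators. Their proofs use explicit formulas for
the solution. They argue that the effect should be very general,
because diffusion is observed so widely, and they ask for a proof which
rests on structural assumptions. Their paper is the starting point of
this one. The first physical example they give is that of particles in
a background gas, and \eqref{eq:system} is the complete kinetic model
of that situation.

\smallskip
The results we know of on the long-time behaviour of the
inhomogeneous system are perturbative. The closest is due to Sotirov
and Yu \cite{SY}. They study the same mass diffusion problem for hard
spheres in one space dimension, with $f$ near vacuum and $F$ near a
Maxwellian, by means of Green's functions. Mixtures near equilibrium on
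the torus are treated in \cite{BD}. For the spatially homogeneous
nonlinear equation in a frozen background, see \cite{BCL}.

For large data, the available global solutions are the renormalised
solutions of DiPerna and Lions \cite{DL1,DL2,Lions}; see \cite{LN} for
mixtures. Their uniqueness cannot be relied upon, and the preprint
\cite{OAI} reports a counterexample on the torus. The classical results
on their asymptotics concern confined gases and proceed by compactness
\cite{Des,Lions}. The rates of Desvillettes and Villani \cite{DV}
require uniform bounds on smoothness, moments and positivity.

\smallskip
To define our class of solutions we introduce the measures
\[
  \mathrm d\mu=B\,\M\NN_*\d n\d v_*\d v\d x,\qquad
  \mathrm d\mu_1=B_{11}\,\M\M_*\d n\d v_*\d v\d x .
\]
Stars and primes denote evaluation at $v_*$, $v'$, $v_*'$, with the
collision rule of the measure in question. The entropy dissipated in
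collisions involving the cloud is
\begin{equation}\label{eq:D}
  D=\frac12\int\dd(X,X')\d\mu+\frac14\int\dd(Z,Z')\d\mu_1,
  \qquad X=gG_*,\quad Z=gg_*,
\end{equation}
where $\dd(y,y')=(y'-y)\log(y'/y)\in[0,\infty]$ and $\dd(0,0)=0$.

\begin{definition}\label{def:admissible}
  A pair $(f,F)$ of nonnegative measurable functions is
  \emph{admissible}, with data $(f_0,F_0)$, if the following hold.
  \begin{itemize}
  \item[(A1)] Along almost every line $t\mapsto(t,x+tv,v)$, the gain
    and loss terms of \eqref{eq:cloud} are integrable on bounded time
    intervals, and \eqref{eq:cloud} holds in integrated form.
  \item[(A2)] The function $t\mapsto\iint f(|v|^2+|\log f|)$ is
    locally bounded, and for all $t\ge0$
    \[
      \iint f(t)=M_0,\qquad
      \iint f(t)|x|\le\iint f_0|x|+\int_0^t\iint f|v| .
    \]
  \item[(A3)] For all $t\ge0$,
    \[
      \iint f(t)\log g(t)+H(F(t))+\int_0^tD\d\tau
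      \le\iint f_0\log g_0+H(F_0).
    \]
  \end{itemize}
  It is a \emph{renormalised solution} of \eqref{eq:system} if
  \eqref{eq:background} also holds in the sense of (A1).
\end{definition}

This is the mild formulation of \cite{DL1}, together with two
consequences of the continuity equation and with the entropy inequality
of \cite{DL2}. Renormalised solutions exist for all data satisfying
\eqref{eq:data}; see Theorem \ref{thm:existence}.

\begin{theorem}[Long-time behaviour]\label{thm:main}
  Assume \eqref{eq:kernels} and \eqref{eq:data}. There is an explicit
  $\alpha\in(0,1/2)$, depending only on $m$, such that every admissible
  pair, and in particular every renormalised solution of
  \eqref{eq:system}, satisfies
  \begin{equation}\label{eq:main}
    \norm{f(t)-M_0\,\Gamma_t(x)\M(v)}_{L^1_{x,v}}\le\frac{C}{(\log t)^{\alpha}}
    \qquad\text{for all }t\ge2,
  \end{equation}
  as well as $H(F(t))\le C(\log t)^{1-2\alpha}$. The constant $C$
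  depends only on $K$, $m$ and the kernels.

  If in addition $\sup_{t\ge0}\iint f^p\M^{1-p}<\infty$ for some $p>1$,
  then the right-hand side of \eqref{eq:main} can be replaced by
  $C't^{-\alpha'}$. Here $\alpha'>0$ depends only on $m$ and $p$, and
  $C'$ depends also on $p$ and on this supremum.
\end{theorem}

Our second result concerns the parabolic scaling
\[
  f^\e(t,x,v)=\e^{-3}f\Big(\frac t{\e^2},\frac x\e,v\Big),\qquad
  f_0^\e(x,v)=\e^{-3}f_0\Big(\frac x\e,v\Big).
\]
The relative entropy $H(F_0)$ is still computed in the original
variables, and the data may depend on $\e$.

\begin{theorem}[Uniform-in-time diffusive limit]\label{thm:limit}
  Assume \eqref{eq:kernels}, and let $\e\in(0,1/2]$ and $K_0\ge1$. Let
  $(f,F)$ be an admissible pair such that $f_0^\e$ is a probability
  density with
  \[
    f_0^\e\le K_0\M,\qquad\iint f_0^\e\,(|x|+|v|^2)\le K_0 .
  \]
  Let $u$ solve $\partial_tu=\kappa\Delta u$ with
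  $u(0)=\int f_0^\e\d v$. Then for all $t>0$
  \[
    \norm{f^\e(t)-u(t,x)\M(v)}_{L^1_{x,v}}
    \le C\sqrt{\e\,\big(1+H(F_0)\big)}\;|\log\e|+C\frac{\e}{\sqrt t},
  \]
  where $C$ depends only on $K_0$, $m$ and the kernels.
\end{theorem}

\begin{table}[ht]
  \centering
  \begin{tabular}{lcc}
    \toprule
    \textbf{Setting}&\textbf{Error in $L^1$}&\textbf{Theorem}\\
    \midrule
    Arbitrary data&$(\log t)^{-\alpha}$&\ref{thm:main}\\
    Solutions bounded in weighted $L^p$&$t^{-\alpha'}$&\ref{thm:main}\\
    Parabolic scaling, $H(F_0)$ bounded&$\sqrt\e\,|\log\e|+\e/\sqrt t$&\ref{thm:limit}\\
    Linear equation&$t^{-1/2}$&\ref{thm:linear}\\
    \bottomrule
  \end{tabular}
  \caption{The convergence rates obtained in this paper.}
\end{table}

\paragraph{Additional comments}
Equation \eqref{eq:background} is never used in the proofs of Theorems
\ref{thm:main} and \ref{thm:limit}. The background may follow any
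dynamics which respects the entropy inequality (A3). For instance, the
choice $F\equiv\NN$ gives the nonlinear Boltzmann equation in a thermal
bath. In this sense our hypotheses are structural, although we do not
treat the arbitrary linear operators envisaged in \cite{CMT}.

For admissible pairs the logarithmic scale in \eqref{eq:main} cannot be
avoided: the estimate fails for every $\alpha>1$ (Remark
\ref{rmk:slow}). We have not tried to optimise $\alpha$.

Theorem \ref{thm:limit} allows $H(F_0)$ to be almost as large as
$1/\e$. Heuristically this is the right threshold. A wind of speed $\e$
in a ball of radius $1/\e$ has relative entropy of order $1/\e$, and in
a time $\e^{-2}$ it displaces the cloud by its own width.

\paragraph{Strategy of the proof}
Besides the lack of regularity, there are two obstacles. First, the
entropy controls $F-\NN$ only in an $L^2$ sense. A diffusing cloud has
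$L^2$ norm of order $t^{-3/4}$, which is not integrable in time, so a
direct estimate of Duhamel's formula fails. Second, $\iint f\log g$
tends to $-\infty$ as the cloud spreads, so (A3) gives no bound which
is uniform in time. The free energy released by one part of the cloud
could, a priori, keep another part concentrated for ever.

At a time of order $T$ we divide phase space into three regions, for a
small $\delta>0$.
\begin{itemize}
\item In the \emph{dilute region} $g<T^{-\delta}$ the gas follows the
  linear equation for all later times, up to a small error. We measure
  the error by a distance of Hellinger type, in which $F-\NN$ appears
  quadratically. The relevant decay is then $t^{-3/2}$, which is
  integrable. This is an analytic version of the idea behind Kakutani's
  theorem and Hellinger processes \cite{Kak,JS}.
\item The \emph{intermediate region} $T^{-\delta}\le g\le T^\delta$
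  carries little mass at a well-chosen time. When the dissipation is
  small the cloud moves almost freely and disperses. A dispersed cloud
  with values in this range is far from local equilibrium, and must
  then dissipate entropy.
\item The \emph{dense region} $g>T^\delta$ is controlled by an entropy
  truncated at the moving level $t^{-5/4}$. If this region kept a mass
  $\omega$, the truncated entropy would be at least
  $(\frac54+\delta)\,\omega\log t$. We show that it can only grow like
  $\frac54\,\omega\log t$.
\end{itemize}

\paragraph{Perspectives}
We do not know whether all renormalised solutions of the full system
converge at an algebraic rate, or whether $H(F(t))$ stays bounded. In
one and two space dimensions $t^{-d/2}$ is not integrable, and our
treatment of the dilute region breaks down. Maxwell molecules, soft
potentials and kernels without cutoff are not covered either.

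\paragraph{Plan of the paper}
Section \ref{sec:prelim} contains the notation and the a priori bounds.
Section \ref{sec:linear} deals with the linear Boltzmann equation. In
Section \ref{sec:dilute} we study the dilute region and prove Theorem
\ref{thm:limit}. The other two regions are treated in Section
\ref{sec:large}, where Theorem \ref{thm:main} is proved. Section
\ref{sec:existence} gives the existence of solutions.

\section{A priori bounds and renormalisation}\label{sec:prelim}

For $k=k(x,v)$ we write $\norm{k}_p$ for the norm of
$L^p(\M\d v\d x)$, and $\rho[k]=\int k\,\M\d v$. Convolutions and
gradients act on $x$. The letters $c,C$ denote positive constants which
may change from line to line. Up to the end of Section \ref{sec:dilute}
they depend only on $m$, the kernels and an upper bound for $M_0$,
unless stated otherwise.

For fixed $n$, the collision map $(v,v_*)\mapsto(v',v_*')$ is a linear
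involution. It preserves Lebesgue measure, $|z|$, $|s|$ and the product
of the two Maxwellians. Hence $\mu$ and $\mu_1$ are invariant under
their collision maps, and $\mu_1$ is also symmetric in $(v,v_*)$. With
$\TT=\partial_t+v\cdot\nabla_x$, equation \eqref{eq:cloud} reads
$\TT g=Q^+-\nu g$, where $Q^+,\nu\ge0$ are determined by
\[
  \norm{kQ^+}_1=\int kX'\d\mu+\int kZ'\d\mu_1,\qquad
  \norm{k\nu}_1=\int kG_*\d\mu+\int kg_*\d\mu_1\qquad(k\ge0).
\]

\begin{lemma}\label{lem:apriori}
  Assume (A2) and (A3). Let $r,E\ge1$ satisfy $\iint f_0|x|\le r$ and
  $\iint f_0\log g_0+H(F_0)\le E$. Then for all $t\ge0$
  \[
    \norm{\jap v^2g(t)}_1+H(F(t))+\int_0^tD\d\tau\le C\big(E+\log(r+t)\big),
    \qquad
    \norm{|x|g(t)}_1\le r+Ct\big(E+\log(r+t)\big).
  \]
\end{lemma}

\begin{proof}
  Let $y(t)=1+\norm{|x|g(t)}_1$, and let $\f$ be the probability
  density proportional to $e^{-|x|/y-|v|^2/4}$. Jensen's inequality
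  gives $\iint f\log(f/\f)\ge M_0\log M_0$, and so
  \[
    \iint f\log g\ge\frac14\iint f|v|^2-3M_0\log y-C .
  \]
  Let $W(t)$ be the supremum over $[0,t]$ of the first quantity in the
  statement. By (A3), $W(t)\le CE+C\sup_{[0,t]}\log y$, which is finite
  by (A2). Again by (A2), $y\le1+r+tW(t)$ on $[0,t]$. Therefore
  $W\le CE+C\log(r+t)+C\log(1+W)$, and both bounds follow.
\end{proof}

The interaction of a function $k\ge0$ with the cloud and with the
perturbation of the background will be measured by
\[
  \II[k]:=\int k\big(\sqrt{G_*}-1\big)^2\d\mu+\int kg_*\d\mu_1 .
\]
Since $G\le2+2(\sqrt G-1)^2$, we have
\begin{equation}\label{eq:loss}
  \norm{k\nu}_1\le C\norm{\jap vk}_1+2\,\II[k].
\end{equation}
The kernel $B$ is unbounded, so $H(F)$ alone does not control
$\II[k]$. A spatial moment of $k$ makes up for this.

\begin{lemma}\label{lem:tails}
  Let $0\le k\le\lambda\le1$ and $R\ge2$. Then
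  \begin{align}
    \int_{|z|>R}(k+k')(1+G_*)\d\mu
    &\le C\lambda H(F)+Ce^{-R}\big(1+\big\||x|^{1/2}k\big\|_1\big),
    \label{eq:tails}\\
    \II[k]&\le C\lambda\big(RH(F)+\norm{\jap vg}_1\big)
    +Ce^{-R}\big(1+\big\||x|^{1/2}k\big\|_1\big).\label{eq:I}
  \end{align}
\end{lemma}

\begin{proof}
  For $|z|>R$ we have $B\le C|z|$. Where $G_*\ge e^{|z|}$ we have
  $|z|(1+G_*)\le4\hh(G_*)$, so this part of \eqref{eq:tails} is at most
  $C\lambda H(F)$. Elsewhere $1+G_*\le2e^{|z|}$, and we use
  \[
    k+k'\le2\cdot\one_{\{|x|\le e^{6|z|}\}}+e^{-3|z|}|x|^{1/2}(k+k').
  \]
  The first term contributes at most
  $C\iint_{|z|>R}|z|e^{19|z|}\M\NN_*\d v\d v_*\le Ce^{-R}$. The second
  contributes at most $Ce^{-R}\||x|^{1/2}k\|_1$, because
  $|z|e^{-2|z|}\le e^{-R}$ and $\M\NN_*\d v\d v_*$ is invariant under
  collisions. This proves \eqref{eq:tails}.

  To obtain \eqref{eq:I}, bound $(\sqrt{G_*}-1)^2$ by $\hh(G_*)$ for
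  $|z|\le R$ and by $1+G_*$ for $|z|>R$, and use
  $B_{11}\le C\jap v\jap{v_*}$.
\end{proof}

\begin{remark}[Renormalisation]\label{rmk:renorm}
  Let $\Phi\ge0$ be absolutely continuous along almost every
  characteristic, with $\TT\Phi=S^+-S^-$ and $S^\pm\ge0$. Suppose that
  $\Phi(t_0)$, $\Phi(t)$ and $S^-\one_{[t_0,t]}$ are integrable. By
  Tonelli's theorem $S^+\one_{[t_0,t]}$ is then integrable as well, and
  \[
    \norm{\Phi(t)}_1-\norm{\Phi(t_0)}_1
    =\int_{t_0}^t\big(\norm{S^+}_1-\norm{S^-}_1\big)\d\tau .
  \]
  To justify a balance law it is therefore enough to check the loss
  terms, which we do with \eqref{eq:loss} and \eqref{eq:I}.
\end{remark}

Finally we record two facts about collisions between the two gases. Put
\[
  \sigma:=\frac{a(2-a)}{16}=\frac{m}{4(1+m)^2}\in\Big(0,\frac1{16}\Big].
\]
Then
\begin{equation}\label{eq:energy}
  |v'|^2-|v|^2=-a(2-a)s^2-2as\,v_*\cdot n\le-8\sigma s^2+C|v_*|^2 .
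\end{equation}
Moreover, for fixed $v$, write $v_*=(v\cdot n-s)n+v_*^\perp$ with
$v_*^\perp\perp n$. Polar coordinates for $v-v'=asn$ give
\begin{equation}\label{eq:carleman}
  \mathrm dv_*\d n=\frac{\mathrm dv_*^\perp\d v'}{a^3s^2}
  \qquad\text{on }\{s>0\}.
\end{equation}

\section{The linear Boltzmann equation}\label{sec:linear}

Write $L=L^+-\nu_0$, where $L^+k=\iint k'B\NN_*\d n\d v_*$ and
$\nu_0=L^+1\le C\jap v$. The equation $\TT k=Lk$ is solved by the Wild
sum
\begin{equation}\label{eq:wild}
  P_tk=\sum_{j\ge0}\int_{0<t_1<\dots<t_j<t}
  \mathsf T_{t_1}L^+\mathsf T_{t_2-t_1}\cdots L^+\mathsf T_{t-t_j}k
  \d t_1\cdots\mathrm dt_j,
\end{equation}
where $\mathsf T_tk(x,v)=e^{-t\nu_0(v)}k(x-tv,v)$. Equivalently,
$P_tk(x,v)=\E_v\,k\big(x-\int_0^tV_\tau\d\tau,V_t\big)$, where $V$ is
the jump process with generator $L$. This process is reversible with
respect to $\M$, and it does not explode by Lemma \ref{lem:moments}.
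Consequently, if $\M k$ is the law of $(x_0,V_0)$, then $\M P_tk$ is
the law of $(x_0+\int_0^tV_\tau\d\tau,V_t)$. On functions of $v$ alone,
$P_t$ acts as $e^{tL}$.

We call an operator \emph{Markov} if it is positive, commutes with
translations in $x$, fixes constants and preserves the integral against
$\M\d v\d x$. Such operators are contractions for $\norm\cdot_1$ and
$\norm\cdot_\infty$, and $P_t$ is one of them.

\begin{theorem}\label{thm:linear}
  The constant $\kappa$ in \eqref{eq:kappa} is well defined and
  positive, and for all $t>0$
  \begin{enumerate}[(a)]
  \item $\norm{\jap vP_tk}_1\le C\norm{\jap vk}_1$ and
    $\norm{|x|P_tk}_1\le\norm{|x|k}_1+Ct\norm{\jap vk}_1$;
  \item $\norm{P_tk}_\infty\le C(1+t)^{-3/2}\norm k_1+Ce^{-ct}\norm k_\infty$;
  \item $\norm{P_tk-\Gamma_t*\rho[k]}_1\le Ct^{-1/2}\norm{\jap vk}_1$.
  \end{enumerate}
\end{theorem}

Estimates of this type are usually derived in $L^2$ by spectral
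methods, in the tradition of \cite{EP}. We need them for data
controlled only in $L^1$, so we give a proof. It combines a
two-collision lower bound as in \cite{CCEY}, a splitting like the one
used for local limit theorems in \cite{BC}, and the Hilbert expansion
of \cite{BSS}.

\subsection{Preliminary results}

\begin{lemma}\label{lem:moments}
  The process $V$ does not explode, and
  $\E_v\jap{V_t}^2\le C\min\{\jap v^2,1+t^{-2/\gamma}\}$.
\end{lemma}

\begin{proof}
  By \eqref{eq:kernels}, $\int Bs^2\d n\ge c|z|^{2+\gamma}$. Hence
  \eqref{eq:energy} gives $L\jap v^2\le C-c\jap v^{2+\gamma}$, which
  excludes explosion. By Dynkin's formula and Jensen's inequality,
  $y(t)=\E_v\jap{V_t}^2$ satisfies $y'\le C-cy^{1+\gamma/2}$ in
  integrated form on every interval. The bound follows by comparison.
\end{proof}

We fix a probability density $\phi$ on $\R^3$, supported in the unit
ball, such that $\sqrt\phi$ is smooth.

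\begin{lemma}[Splitting lemma]\label{lem:splitting}
  There are $\theta\in(0,1)$ and Markov operators $A,\tilde A$ such that
  \[
    P_3k=\theta\,\phi*Ak+(1-\theta)\tilde Ak .
  \]
  Moreover $Ak=\rho[k]$ if $k$ does not depend on $x$, and in general
  $\sup_v\int|Ak|\d x\le\norm k_1$.
\end{lemma}

\begin{proof}
  For every $R>0$ there is $c_R>0$ such that
  \begin{equation}\label{eq:gain}
    L^+k(v)\ge c_R\int_{|v'|\le R}k(v')\d v'
    \qquad\text{for }|v|\le R,\ k\ge0 .
  \end{equation}
  This follows from \eqref{eq:carleman}, since $B\NN_*\ge c_Rs$ when
  $|v_*^\perp|\le1$ and $0<s\le2R/a$.

  By Lemma \ref{lem:moments} we can fix $R$ such that
  $q(v):=\P_v(|V_1|\le R)\ge1/2$ for all $v$. Let $\one_R$ be the
  indicator function of $\{|v|\le R\}$ and let
  $\Pi k=\one_R\,\rho[\one_Rk]$. Keep only the term $j=2$ of
  \eqref{eq:wild}, and use \eqref{eq:gain} with radius $R+2$. For
  $k\ge0$ and $|v|\le R$ this gives
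  \[
    P_1k(x,v)\ge c\int_0^{1/4}\!\!\int_{3/4}^1\int_{|v_2|\le R}\int_{|v_1|\le R+2}
    k(x-y,v_2)\d v_1\d v_2\d t_2\d t_1,
  \]
  where $y=t_1v+(t_2-t_1)v_1+(1-t_2)v_2$. As $v_1$ varies, $y$ covers
  the unit ball, and $\mathrm dv_1\ge\mathrm dy$. Hence
  $P_1k\ge c\,\phi*\Pi k$.

  Define $Ak=q^{-1}P_1\Pi P_1(k/q)$. For $k\ge0$ we have
  $Ak\le4P_1\Pi P_1k$, so $P_3k\ge\theta\,\phi*Ak$ for some
  $\theta\in(0,1)$. Since $e^L$ is symmetric and $e^L\one_R=q$, for
  $k=k(v)$ we find $Ak=\rho[\one_Re^L(k/q)]=\rho[k]$. For general $k$
  it follows that $\int Ak\d x=\rho[\int k\d x]$ for every $v$. Thus
  $A$ is Markov and has the stated properties. The operator
  $\tilde A=(P_3-\theta\,\phi*A)/(1-\theta)$ is then Markov too.
\end{proof}

For bounded $\f=\f(v)$ with $\rho[\f]=0$, the lemma gives
$\|e^{3L}\f\|_\infty\le(1-\theta)\norm\f_\infty$. Together with Lemma
\ref{lem:moments} this yields
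\begin{equation}\label{eq:ergodic}
  \big|e^{tL}\f-\rho[\f]\big|\le Ce^{-ct}\jap v^i
  \qquad\text{whenever }|\f|\le\jap v^i,\quad i=1,2 .
\end{equation}

\subsection{Proof of Theorem \ref{thm:linear}}

Part (a) follows from Lemma \ref{lem:moments} and the description of
$\M P_tk$ as a law.

\medskip\noindent\textbf{The correctors.}
By \eqref{eq:ergodic}, $\chi=\int_0^\infty e^{tL}v\d t$ satisfies
$-L\chi=v$ and $|\chi|\le C\jap v$. By isotropy
$\rho[v\otimes\chi]=\kappa\,\mathrm{Id}$, with
$3\kappa=\frac12\iiint|\chi'-\chi|^2B\M\NN_*\d n\d v_*\d v$. This is
positive because $L\chi\neq0$. In the same way we find a matrix
$\Theta(v)$ with $-L\Theta=v\otimes\chi-\kappa\,\mathrm{Id}$ and
$|\Theta|\le C\jap v^2$.

\medskip\noindent\textbf{Smoothing.}
Convolution commutes with $A$ and $\tilde A$. Lemma \ref{lem:splitting}
therefore gives
\[
  P_{3N}k=\sum_{j=0}^N\binom Nj\theta^j(1-\theta)^{N-j}\,\phi^{*j}*A_{N,j}k,
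\]
where $A_{N,j}$ is an average of products of $j$ factors $A$ and $N-j$
factors $\tilde A$. For $j\ge1$ we can place the convolution next to a
factor $A$, which shows that
$\|\phi^{*j}*A_{N,j}k\|_\infty\le\|\phi^{*j}\|_\infty\norm k_1$.

By Stam's inequality \cite{Stam}, the Fisher information of $\phi^{*j}$
is at most $1/j$ times that of $\phi$. So
$\|\nabla\phi^{*j}\|_1\le Cj^{-1/2}$. Distributing derivatives among
the factors, we get $\|\nabla^i\phi^{*j}\|_1\le Cj^{-i/2}$ for
$i\le3$. In turn $\|\phi^{*j}\|_\infty\le Cj^{-3/2}$ and
$\|\phi^{*j}-\Gamma_1*\phi^{*j}\|_1\le Cj^{-1/2}$. The binomial average
of $j^{-i/2}\one_{j\ge1}$ is at most $C(1+N)^{-i/2}$, and the term
$j=0$ has weight $(1-\theta)^N$. Taking $N=\lfloor t/3\rfloor$ we
obtain (b), and also
\begin{gather}
  \norm{P_t\nabla^ik}_1\le C(1+t)^{-i/2}\norm k_1+Ce^{-ct}\norm{\nabla^ik}_1
  \qquad(i=1,2),\label{eq:smooth}\\
  \norm{P_t(k-\Gamma_1*k)}_1\le C(1+t)^{-1/2}\norm k_1 .\label{eq:mollify}
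\end{gather}

\medskip\noindent\textbf{Proof of (c).}
We may assume $t\ge1$ and $\norm{\jap vk}_1=1$. Let
\[
  u(t)=\Gamma_{1+t}*\rho[k],\qquad h(t)=e^{tL}\,\Gamma_1*(k-\rho[k]),
\]
so that $k=(k-\Gamma_1*k)+h(0)+u(0)$. The first term is handled by
\eqref{eq:mollify}.

For the second, \eqref{eq:ergodic} and duality give
$\norm{\jap vh(\tau)}_1+\norm{\jap v\nabla h(\tau)}_1\le Ce^{-c\tau}$.
By Duhamel's formula
$P_th(0)=h(t)-\int_0^tP_{t-\tau}\operatorname{div}_x(vh(\tau))\d\tau$.
So \eqref{eq:smooth} yields $\norm{P_th(0)}_1\le Ct^{-1/2}$.

For the third, let $\tilde u=u-\chi\cdot\nabla u+\Theta:\nabla^2u$. By
the choice of the correctors,
\[
  S:=(\TT-L)\tilde u=-\kappa\,\chi\cdot\nabla\Delta u
  +\Theta:\nabla^2(\kappa\Delta u+v\cdot\nabla u).
\]
Every term contains at least three derivatives of $u$, and
$\|\nabla^iu(\tau)\|_1\le C(1+\tau)^{-i/2}$. The contraction property
and \eqref{eq:smooth} with $i=2$ give
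\[
  \norm{P_{t-\tau}S(\tau)}_1
  \le C\min\big\{(1+\tau)^{-3/2},\ (1+t-\tau)^{-1}(1+\tau)^{-1/2}\big\}.
\]
Integrating in $\tau$, we get
$\norm{P_t\tilde u(0)-\tilde u(t)}_1\le Ct^{-1/2}$. The same bound
holds for $P_t(\tilde u(0)-u(0))$, by \eqref{eq:smooth} with $i=1$. It
also holds for $\tilde u(t)-u(t)$ and for $u(t)-\Gamma_t*\rho[k]$. This
proves (c).\qed

\section{The dilute region and the diffusive limit}\label{sec:dilute}

Let $(f,F)$ be admissible, with $r$ and $E$ as in Lemma
\ref{lem:apriori}. Given $t_0\ge0$ and $\lambda\in(0,1]$, we take any
function $k_0$ with
\[
  0\le k_0\le\min\{g(t_0),\lambda\},
\]
and compare $g(t)$ with $k(t)=P_{t-t_0}k_0$ by means of
\[
  \Delta(t):=\norm{\frac{(g-k)^2}{g+k}}_1 ,
\]
with the convention $0/0=0$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:CS}
  \norm{g(t)-k(t)}_1^2\le2M_0\,\Delta(t).
\end{equation}
The main result of this section is the following.

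\begin{proposition}\label{prop:dilute}
  Let $\Lambda=\log(r+E+t_0+1/\lambda)$. For all $t\ge t_0$,
  \[
    \Delta(t)\le\Delta(t_0)+C\lambda^{1/3}\Lambda\,(E+\Lambda)+\frac C{r+t_0}.
  \]
\end{proposition}

It will be important that the coefficient of $\Delta(t_0)$ is exactly
one.

\subsection{A stability inequality}

\begin{lemma}\label{lem:stability}
  For all $t\ge t_0$ we have
  $\Delta(t)\le\Delta(t_0)+8\int_{t_0}^t\II[k(\tau)]\d\tau$.
\end{lemma}

\begin{proof}
  Let $w=k/(g+k)$ and $\Phi=gk/(g+k)=gw=k(1-w)$. Since both masses are
  conserved,
  \[
    \Delta(t)=M_0+\norm{k_0}_1-4\norm{\Phi(t)}_1 .
  \]
  The function $\Phi$ is Lipschitz in $(g,k)$, and along
  characteristics
  \[
    \TT\Phi=w^2(Q^+-\nu g)+(1-w)^2(L^+k-\nu_0k).
  \]
  This also holds almost everywhere on $\{g=k=0\}$, where $\TT g$,
  $\TT k$ and $\TT\Phi$ all vanish. As $w^2g\le k/4$, the loss terms
  are integrable on bounded time intervals, by \eqref{eq:loss},
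  \eqref{eq:I} and Theorem \ref{thm:linear}(a). So Remark
  \ref{rmk:renorm} applies. We drop the gain term of the collisions
  within the cloud and use the invariance of $\mu$, obtaining
  \[
    \frac{\mathrm d}{\mathrm dt}\norm\Phi_1
    \ge\int\Big[gG_*\big((w')^2-w^2\big)+k\big((1-w')^2-(1-w)^2\big)\Big]\d\mu
    -\frac14\int kg_*\d\mu_1 .
  \]
  Let $\xi=w'-w$. The expression in square brackets equals
  $2\Phi(G_*-1)\xi+(gG_*+k)\xi^2$. Since $\Phi\le\min\{g,k\}$, it is at
  least
  \[
    \Phi\big[2(G_*-1)\xi+(G_*+1)\xi^2\big]
    \ge-\Phi\,\frac{(G_*-1)^2}{G_*+1}
    \ge-2k\big(\sqrt{G_*}-1\big)^2 .
  \]
  Hence $\frac{\mathrm d}{\mathrm dt}\norm\Phi_1\ge-2\,\II[k]$, which
  is the claim.
\end{proof}

\subsection{Proof of Proposition \ref{prop:dilute}}

By Theorem \ref{thm:linear} and Lemma \ref{lem:apriori},
\[
  \norm{k(t)}_\infty\le\min\{\lambda,C(t-t_0)^{-3/2}\},\qquad
  1+\big\||x|^{1/2}k(t)\big\|_1\le C(r+E+t)^2 .
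\]
We apply \eqref{eq:I} with $\norm{k(t)}_\infty$ in place of $\lambda$
and with $R=4\log(r+E+t)$. This gives
\[
  \II[k(t)]\le C\min\{\lambda,(t-t_0)^{-3/2}\}\,R\,(E+R)+\frac C{(r+t)^2}.
\]
Put $t-t_0=\lambda^{-2/3}\tau$, so that $R\le C\Lambda\log(e+\tau)$.
The integral of the first term over $(t_0,\infty)$ is then at most
\[
  C\lambda^{1/3}\Lambda\,(E+\Lambda)\int_0^\infty\min\{1,\tau^{-3/2}\}\log^2(e+\tau)\d\tau .
\]
The last integral is finite, and Lemma \ref{lem:stability} concludes
the proof.\qed

\subsection{Proof of Theorem \ref{thm:limit}}

Here constants may depend on $K_0$. The left-hand side of the estimate
is at most $2$, so we may assume that $\lambda:=K_0\e^3\le1$ and
$E:=1+H(F_0)\le1/\e$. Then $g_0\le\lambda$ and $\iint f_0\log g_0\le0$.
We apply Proposition \ref{prop:dilute} with $r=K_0/\e$, $t_0=0$ and
$k_0=g_0$. Since $\Delta(0)=0$ and $\Lambda\le C|\log\e|$, inequality
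\eqref{eq:CS} gives
\[
  \sup_{t\ge0}\norm{g(t)-P_tg_0}_1\le C\sqrt{\e E}\,|\log\e| .
\]
By Theorem \ref{thm:linear}(c),
$\norm{P_tg_0-\Gamma_t*\rho[g_0]}_1\le Ct^{-1/2}$. We evaluate both
bounds at time $t/\e^2$. The rescaling in $x$ preserves $L^1$ norms, so
the theorem follows.\qed

\section{Long-time behaviour for large data}\label{sec:large}

In this section $(f,F)$ is admissible and constants may depend on $K$.
With $\ell(t)=\log(e+t)$, Lemma \ref{lem:apriori} gives
\begin{equation}\label{eq:bounds}
  \norm{\jap v^2g(t)}_1+H(F(t))+\int_0^tD\d\tau\le C\ell(t),\qquad
  \norm{|x|g(t)}_1\le C(1+t)\,\ell(t).
\end{equation}
We set
\[
  \delta:=\frac\sigma{30},\qquad b:=\frac g{1+g}.
\]
Note that $0\le b\le1$ and $\norm b_2^2\le\norm b_1\le M_0$.

\subsection{Preliminary results}

The first lemma is a coercivity estimate at a fixed time. It does not
require any pointwise bound on the background.

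\begin{lemma}\label{lem:coercive}
  For every $Y\ge2$,
  \[
    \norm b_2^2\le C\Big(D+\sqrt{H(F)}\,\norm{\rho[b]}_2+\frac{H(F)}Y
    +Y\norm{\rho[b]}_2^{2\sigma}\Big).
  \]
\end{lemma}

\begin{proof}
  For $v\ne0$ let
  \[
    \mathcal S_v=\big\{(v_*,n):\ v\cdot n\ge|v|/2,\ |v_*|\le1,\ v_*\cdot n\le-1/2\big\}.
  \]
  On this set $(1+|v|)/2\le s\le|z|\le1+|v|$, and so $B\ge c$. Hence
  the measure
  $\mathrm d\pi=\one_{\mathcal S_v}\M\NN_*\d n\d v_*\d v\d x$ is at
  most $C\d\mu$. By rotational invariance $\int_{\mathcal S_v}\NN_*$ is
  a positive constant, so $\norm b_2^2=C\int b^2\d\pi$. We divide this
  integral into four parts.

  \smallskip\noindent\emph{Case 1: $G_*<1/2$.}
  The function $\zeta(x)=\int\one_{\{G<1/2\}}\NN\d v$ satisfies
  $\int\zeta^2\le\int\zeta\le CH(F)$. This part is therefore at most
  $C\int\rho[b]\zeta\d x\le C\sqrt{H(F)}\norm{\rho[b]}_2$.

  \smallskip\noindent\emph{Case 2: $G_*'>Y$.}
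  We use $b\le1$ and the invariance of $\M\NN_*\d v\d v_*$. This part
  is at most $C\iint\one_{\{G>Y\}}\NN\d v\d x\le CH(F)/Y$.

  \smallskip\noindent\emph{Case 3: $G_*\ge1/2$, $G_*'\le Y$ and
    $g'\le g/(4Y)$.}
  Here $X'\le g/4\le X/2$, so $\dd(X,X')\ge cX\ge cb^2$. This part is
  at most $CD$.

  \smallskip\noindent\emph{Case 4: $g'>g/(4Y)$.}
  Here $b\le4Yb'$, so this part is at most $4Y\int bb'\d\pi$. On
  $\mathcal S_v$, \eqref{eq:energy} gives
  $|v'|^2\le(1-2\sigma)|v|^2+C$, that is,
  $\M(v')\ge c\M(v)^{1-2\sigma}$. Since $s\ge1/2$ and
  $|v_*^\perp|\le1$, formula \eqref{eq:carleman} gives
  \[
    \int_{\mathcal S_v}b'\NN_*\d n\d v_*\le C\M(v)^{2\sigma-1}\rho[b].
  \]
  By H\"older's inequality,
  $\int b\M^{2\sigma}\d v\le\int(b\M)^\sigma\M^\sigma\d v\le C\rho[b]^\sigma$.
  Consequently
  \[
    \int bb'\d\pi\le C\int\rho[b]^{1+\sigma}\d x
    \le CM_0^{1-\sigma}\norm{\rho[b]}_2^{2\sigma}.\qedhere
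  \]
\end{proof}

The second lemma is a form of the $L^2$ averaging estimate of
\cite{GLPS}.

\begin{lemma}\label{lem:dispersion}
  Let $0\le h_0\le1$ with $\norm{h_0}_1\le M_0$, and let
  $h(t,x,v)=h_0(x-tv,v)$. Then
  $\int_0^\tau\norm{\rho[h(t)]}_2^2\d t\le C\tau^{1/4}$ for all
  $\tau>0$.
\end{lemma}

\begin{proof}
  The Fourier transform of $\rho[h]$ in $x$ is
  $\hat\rho(t,\xi)=\int e^{-itv\cdot\xi}\,\hat h_0(\xi,v)\M\d v$, and
  $|\hat\rho|\le M_0$. Apply Plancherel's theorem in $t$, and the
  Cauchy--Schwarz inequality in the components of $v$ orthogonal to
  $\xi$. This gives
  \[
    \int_\R|\hat\rho(t,\xi)|^2\d t\le\frac C{|\xi|}\int|\hat h_0(\xi,v)|^2\M\d v .
  \]
  Use the first bound for $|\xi|\le\tau^{-1/4}$ and the second for
  $|\xi|>\tau^{-1/4}$.
\end{proof}

The last lemma bounds the error made in the $H$-theorem when the
logarithm is truncated.

\begin{lemma}\label{lem:log}
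  For $y,y'>0$ and $h,h'\ge0$,
  \[
    (y'-y)\log\frac{y'+h'}{y+h}\ge-\big(\sqrt h-\sqrt{h'}\big)^2 .
  \]
\end{lemma}

\begin{proof}
  By symmetry we may assume $y'>y$. Let $\xi=y'-y+h'>0$. The left-hand
  side is negative only if $\xi<h$, and then its absolute value is
  \[
    (\xi-h')\log\frac{y+h}{y+\xi}\le(\xi-h')\Big(\frac h\xi-1\Big)
    =h+h'-\xi-\frac{hh'}\xi\le h+h'-2\sqrt{hh'} .\qedhere
  \]
\end{proof}

\subsection{The intermediate region}

\begin{proposition}\label{prop:intermediate}
  For every $T\ge2$ there is a time $t_T\in[T,2T]$ such that
  \[
    \norm{g(t_T)\,\one_{\{T^{-\delta}\le g(t_T)\le T^\delta\}}}_1\le CT^{-\delta}.
  \]
\end{proposition}

\begin{proof}
  Write $\ell=\ell(2T)$. We have $\TT b=S:=(1+g)^{-2}(Q^+-\nu g)$. We
  estimate $S$ by the dissipation, as is done in hydrodynamic limits
  \cite{BGL,GSR}. Since $(\sqrt{y'}-\sqrt y)^2\le\frac14\dd(y,y')$,
  \[
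    |y'-y|\le\sqrt{y\,\dd(y,y')}+\dd(y,y').
  \]
  We apply this to $(X,X')$ and to $(Z,Z')$, and use the
  Cauchy--Schwarz inequality. For $t\le2T$ we find
  \[
    \norm S_1\le C\sqrt{\norm{b\nu}_1D}+CD\le C\ell\sqrt D+CD .
  \]
  In the last step we used \eqref{eq:loss}, \eqref{eq:bounds}, and
  \eqref{eq:I} with $\lambda=1$ and $R=4\ell$. Hence
  $\int_T^{2T}(\norm S_1+D)\d t\le C\ell^2T^{1/2}$.

  Divide $[T,2T]$ into $\lfloor T^{5/7}\rfloor$ equal intervals. One of
  them, which we call $I$, satisfies
  \[
    \int_I(\norm S_1+D)\d t\le C\ell^2T^{-3/14},\qquad |I|\ge T^{2/7}.
  \]
  Let $h$ be the solution of $\TT h=0$ which equals $b$ at the left
  endpoint of $I$. As $|\rho[b]-\rho[h]|\le1$, on $I$ we have
  \[
    \norm{\rho[b]-\rho[h]}_2^2\le\norm{b-h}_1\le C\ell^2T^{-3/14}.
  \]
  By Lemma \ref{lem:dispersion}, the mean of $\norm{\rho[h]}_2^2$ over
  $I$ is at most $C|I|^{-3/4}\le CT^{-3/14}$. So there is $t_T\in I$ at
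  which
  \[
    \norm{\rho[b]}_2^2+D\le C\ell^2T^{-3/14}\le CT^{-1/5}.
  \]
  Now apply Lemma \ref{lem:coercive} with $Y=2T^{\sigma/10}$. Since
  $\sigma/10=3\delta$, it gives
  $\norm{b(t_T)}_2^2\le C\ell\,T^{-3\delta}\le CT^{-2\delta}$. Finally,
  if $T^{-\delta}\le g\le T^\delta$ then
  $g/b^2=(1+g)^2/g\le4T^\delta$, and the claim follows.
\end{proof}

\subsection{The dense region}

Let $\lambda(t)=(1+t)^{-5/4}$. This level is integrable in time, and it
is much larger than the height $t^{-3/2}$ of the heat kernel. We define
the truncated entropy and the mass remaining above this level by
\[
  \mathcal E(t)=\norm{(g+\lambda)\log\Big(1+\frac g\lambda\Big)}_1+H(F(t)),\qquad
  \mathcal R(t)=\norm{g-\lambda\log\Big(1+\frac g\lambda\Big)}_1\in[0,M_0].
\]

\begin{proposition}\label{prop:entropy}
  There is a constant $C_0$ such that for all $t\ge0$
  \[
    \mathcal E(t)\le U(t):=C_0+\frac54\int_0^t\frac{\mathcal R(\tau)}{1+\tau}\d\tau .
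  \]
\end{proposition}

\begin{proof}
  \textbf{The balance law.}
  Let $\psi(t,y)=\int_0^y\log(1+\lambda(t)/\xi)\d\xi$. Then
  \begin{equation}\label{eq:psi}
  \begin{gathered}
    y\log y+\psi-y\log\lambda=(y+\lambda)\log\Big(1+\frac y\lambda\Big),\\
    \partial_t(\psi-y\log\lambda)=\frac5{4(1+t)}
    \Big(y-\lambda\log\Big(1+\frac y\lambda\Big)\Big).
  \end{gathered}
  \end{equation}
  We first check that $\psi(t,g)$ satisfies an exact balance law. The
  function $k=g\log(1+\lambda/g)$ is at most $\min\{1,\sqrt g\}$.
  Separating the cases $g\ge\jap x^{-10}$ and $g<\jap x^{-10}$, we get
  $k\le C\jap x^{1/2}g+\jap x^{-5}$. So
  $\|(|x|^{1/2}+\jap v)k\|_1$ is locally bounded in time, by
  \eqref{eq:bounds}. By \eqref{eq:loss} and \eqref{eq:I}, the same is
  true of the loss term $\norm{k\nu}_1$. Also $\psi(t,g)\le k+g$ and
  $0\le-\partial_t\psi(t,g)\le\frac54g$.

  We can thus apply Remark \ref{rmk:renorm} to
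  $\int_0^g\log(1+\lambda/(\xi+\eta))\d\xi$ and let $\eta\downarrow0$.
  Each term converges monotonically. We conclude that the gain term
  $Q^+\log(1+\lambda/g)$ is integrable on bounded time intervals, with
  $0\cdot\infty=0$, and that the balance law holds. In particular its
  collision terms may be symmetrised in the usual way.

  We add this balance law to (A3), and use \eqref{eq:psi} and the
  conservation of mass. The result is
  \begin{equation}\label{eq:balance}
    \mathcal E(t)+\int_0^t\Big(\frac12\int J\d\mu+\frac14\int J_1\d\mu_1\Big)\d\tau
    \le\mathcal E(0)+\frac54\int_0^t\frac{\mathcal R(\tau)}{1+\tau}\d\tau,
  \end{equation}
  where
  \[
    J=(X'-X)\log\frac{X'+\lambda G_*'}{X+\lambda G_*},\qquad
    J_1=(Z'-Z)\log\frac{(g'+\lambda)(g_*'+\lambda)}{(g+\lambda)(g_*+\lambda)} .
  \]
  Because the dissipation is finite, $X$ and $X'$ are almost everywhere
  either both positive or both zero. In the latter case $J$ is
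  understood to be $0$, and likewise for $J_1$. By \eqref{eq:data},
  $\mathcal E(0)\le C$. It remains to bound the integrals of the
  negative parts $J^-$ and $J_1^-$ over all times.

  \medskip\noindent\textbf{Estimate of $J_1$.}
  Apply Lemma \ref{lem:log} with $h=\lambda(g+g_*)+\lambda^2$. It gives
  $J_1^-\le|h-h'|\le\lambda(g+g_*+g'+g_*')$. Hence
  $\int J_1^-\d\mu_1\le C\lambda(t)\ell(t)$.

  \medskip\noindent\textbf{Estimate of $J$.}
  Let $R=4\ell(t)$. By Lemma \ref{lem:log},
  \begin{equation}\label{eq:Jminus}
    J^-\le\lambda\big(\sqrt{G_*}-\sqrt{G_*'}\big)^2\le2\lambda\big(\hh(G_*)+\hh(G_*')\big),
  \end{equation}
  so $\int_{|z|\le R}J^-\d\mu\le C\lambda(t)\ell(t)^2$.

  For $|z|>R$ it suffices, by symmetry, to consider the set where
  $X'>X$ and $J<0$. There $G_*>G_*'$, so the first inequality in
  \eqref{eq:Jminus} gives $J^-\le\lambda G_*$. We also have
  \[
    J^-\le X'\log\frac{X'+\lambda G_*}{X'+\lambda G_*'}
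    \le g'G_*'\log\frac{G_*}{G_*'}\le g'G_* .
  \]
  Thus $J^-\le\min\{g',\lambda\}\,G_*$ on this set. By \eqref{eq:tails}
  with $k=\min\{g,\lambda\}$, and by \eqref{eq:bounds},
  \[
    \int_{|z|>R}J^-\d\mu\le C\lambda(t)\ell(t)+C(1+t)^{-2}.
  \]
  All these bounds are integrable over $(0,\infty)$, so
  \eqref{eq:balance} proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

For $T\ge2$ let $t_T$ be given by Proposition \ref{prop:intermediate}.
We define the mass of the dense region and the dilute part of the cloud
by
\[
  \omega(T)=\norm{g(t_T)\one_{\{g(t_T)>T^\delta\}}}_1,\qquad
  k_0=g(t_T)\one_{\{g(t_T)<T^{-\delta}\}} .
\]
Let $k(t)=P_{t-t_T}k_0$, and let $\Delta$ be as in Section
\ref{sec:dilute}. By Proposition \ref{prop:intermediate},
\begin{equation}\label{eq:defect}
  \Delta(t_T)=M_0-\norm{k_0}_1\le\omega(T)+CT^{-\delta}.
\end{equation}
Proposition \ref{prop:dilute}, applied at time $t_T$ and at level
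$T^{-\delta}$, then gives
\begin{equation}\label{eq:Delta}
  \Delta(t)\le\omega(T)+CT^{-\delta/4}\qquad\text{for all }t\ge t_T .
\end{equation}

\medskip\noindent\textbf{Estimate of $\mathcal R$.}
At time $4T$ we have $\lambda(4T)\ge cT^{-5/4}$, and $k\le CT^{-3/2}$
by Theorem \ref{thm:linear}(b). Where $g\le T^{-11/8}$,
\[
  g-\lambda\log\Big(1+\frac g\lambda\Big)\le\frac{g^2}{2\lambda}\le CT^{-1/8}g .
\]
Where $g>T^{-11/8}$, the same quantity is at most
\[
  g\le\frac{(g-k)^2}{g+k}+3k\le\frac{(g-k)^2}{g+k}+CT^{-1/8}g .
\]
Integrating and using \eqref{eq:Delta}, we obtain
\begin{equation}\label{eq:R}
  \mathcal R(4T)\le\omega(T)+CT^{-\delta/4}.
\end{equation}

\medskip\noindent\textbf{Estimate of $\omega$.}
In the dense region at time $t_T$ we have
$g/\lambda\ge T^{5/4+\delta}$. Since $U$ is nondecreasing, Proposition
\ref{prop:entropy} gives
\begin{equation}\label{eq:omega}
  \Big(\frac54+\delta\Big)\,\omega(T)\log T\le\mathcal E(t_T)\le U(4T).
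\end{equation}
Let $\vartheta=5/(5+4\delta)<1$. Combining \eqref{eq:R} and
\eqref{eq:omega} with $T=t/4$, we get for almost every $t\ge8$
\[
  U'(t)=\frac54\,\frac{\mathcal R(t)}{1+t}
  \le\frac{\vartheta\,U(t)}{t\log(t/4)}+Ct^{-1-\delta/4}.
\]
So the derivative of $U(t)(\log(t/4))^{-\vartheta}$ is at most
$Ct^{-1-\delta/4}$, which is integrable. As $U(8)\le C$, we conclude
that
\begin{equation}\label{eq:final}
  H(F(t))\le U(t)\le C(\log t)^{\vartheta},\qquad
  \omega(T)\le C(\log T)^{\vartheta-1}\qquad(t,T\ge2).
\end{equation}

\medskip\noindent\textbf{Final estimate.}
It is enough to consider $t\ge16$. Take $T=t^{1/4}$, so that
$t_T\le t/2$. We use Theorem \ref{thm:linear}(c) and the bounds
$\norm{\nabla\Gamma_\tau}_1\le C\tau^{-1/2}$ and
$\norm{\partial_\tau\Gamma_\tau}_1\le C/\tau$. They give
\[
  \norm{k(t)-M_0\Gamma_t}_1
  \le\frac C{\sqrt t}\norm{(\jap v+|x|)k_0}_1+C\frac{t_T}t+M_0-\norm{k_0}_1
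  \le\omega(T)+CT^{-\delta},
\]
where the last step follows from \eqref{eq:bounds} and
\eqref{eq:defect}. Together with \eqref{eq:CS} and \eqref{eq:Delta},
this yields
\[
  \norm{g(t)-M_0\Gamma_t}_1\le C\big(\omega(T)+T^{-\delta/4}\big)^{1/2}.
\]
By \eqref{eq:final}, the first part of the theorem holds with
$\alpha=(1-\vartheta)/2=2\delta/(5+4\delta)$.

If $\iint f^p\M^{1-p}=\norm g_p^p$ is bounded, then
$\omega(T)\le T^{-\delta(p-1)}\sup_t\norm{g(t)}_p^p$. This gives the
second part, with $\alpha'=\frac\delta8\min\{p-1,\frac14\}$.\qed

\section{Existence of renormalised solutions}\label{sec:existence}

We have not found a reference for a mixture in which one gas vanishes
at infinity and the other does not, so we include a proof. The method
is that of DiPerna and Lions \cite{DL1,DL2}, with the simplification
due to Lions \cite{Lions}.

\begin{theorem}\label{thm:existence}
  Under \eqref{eq:kernels} and \eqref{eq:data}, system
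  \eqref{eq:system} has a renormalised solution in the sense of
  Definition \ref{def:admissible}.
\end{theorem}

We use the following averaging lemma \cite{GLPS,DL1}. Suppose that
$h^l$ is bounded in $L^\infty$ and that $\TT h^l$ is weakly relatively
compact in $L^1_{\rm loc}$. Then $\int h^l\f(v)\d v$ is relatively
compact in $L^1_{\rm loc}(\mathrm dt\d x)$ for every bounded $\f$ with
compact support. We also use that weak $L^1$ convergence is preserved
under multiplication by a bounded sequence which converges in measure.

\begin{proof}
  Write $(g_1,g_2)=(g,G)$, $(\M_1,\M_2)=(\M,\NN)$ and
  $X_{ij}=g_i(v)g_j(v_*)$. The system reads $\TT g_i=Q_i^+-Q_i^-$, with
  $Q_i^-=\nu_ig_i$. Let $\varrho=\sum_j\int\jap vg_j\M_j\d v$, so that
  $\nu_i\le C\jap v\varrho$.

  \medskip\noindent\textbf{Approximation.}
  Let $\zeta(y)=\min\{1,(2-y)_+\}$. For $l\in\mathbb N$ we multiply
  $B_{ij}$ by
  \[
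    \theta^l_{ij}=\one_{\{|x|\le l\}}\one_{\{m_i|v|^2+m_j|v_*|^2\le l\}}\,
    \zeta(g_i/l)\,\zeta(g_{j*}/l)\,\zeta(g_i'/l)\,\zeta(g_{j*}'/l).
  \]
  This factor is invariant under collisions and under exchange of the
  two particles. The truncated terms $Q_i^{\pm,l}$, evaluated on
  positive parts, are bounded, have bounded support, and are Lipschitz
  in the supremum norm. Picard iteration gives a global solution
  $(g_1^l,g_2^l)$ with the given data. It is nonnegative, because the
  loss term vanishes where $g_i^l\le0$.

  On bounded time intervals this solution differs from free transport
  by a bounded function with bounded support, and it satisfies (A2). In
  the balance law for $\hh(g_i^l)$ all collision terms are bounded
  except $Q_i^{+,l}\log^-g_i^l$. This term has a sign, so it is
  integrable by monotone convergence, as in the proof of Proposition
  \ref{prop:entropy}. Symmetrising, we obtain (A3) with the truncated
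  kernels, and with the dissipation due to $Q_{22}$ added to $D$. So
  the bounds of Lemma \ref{lem:apriori} hold uniformly in $l$, for this
  total dissipation.

  \medskip\noindent\textbf{Compactness.}
  We also have $\frac m4|v|^2G\le\hh(G)+e^{m|v|^2/4}$. Hence the
  sequences $\jap vg_i^l\M_i$ are equi-integrable and tight in $v$,
  locally in $(t,x)$. Along a subsequence,
  $g_i^l\rightharpoonup g_i$.

  Let $\beta_\eta(y)=y/(1+\eta y)$, with $1/\eta\in\mathbb N$. The
  sequence $\beta_\eta'(g_i^l)Q_i^{-,l}\le C\jap v\varrho^l/\eta$ is
  locally equi-integrable. So is $\beta_\eta'(g_i^l)Q_i^{+,l}$, because
  $y'\le Yy+2\dd(y,y')/\log Y$ for all $Y\ge2$. The averaging lemma
  therefore applies to $\beta_\eta(g_i^l)$. As $\eta\to0$,
  $g_i^l-\beta_\eta(g_i^l)\to0$ in $L^1_{\rm loc}(\mathrm dx\d v)$,
  uniformly in $l$ and locally uniformly in $t$. It follows that
  $\int\f g_i^l\M_i\d v$ converges strongly in $L^1_{\rm loc}$ whenever
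  $|\f(v)|\le C\jap v$. In particular the untruncated frequencies
  $\nu_i^l$ converge to $\nu_i$ in $L^1_{\rm loc}$, and we may assume
  that $\varrho^l\to\varrho$ almost everywhere.

  Next, for each $\e>0$,
  \begin{equation}\label{eq:products}
    \frac{\theta_{ij}^lX_{ij}^l}{1+\e\varrho^l}\rightharpoonup\frac{X_{ij}}{1+\e\varrho}
    \quad\text{weakly in }
    L^1_{\rm loc}\big(\mathrm dt\d x;L^1(B_{ij}\M_i\M_{j*}\d n\d v_*\d v)\big).
  \end{equation}
  Indeed, the sequence is equi-integrable and tight because
  $B_{ij}\le C\jap v\jap{v_*}$. The factor $\theta^l_{ij}$ tends to $1$
  locally in measure. Testing against tensor products, and using the
  strong convergence of averages, identifies the limit. By invariance
  under collisions, \eqref{eq:products} also holds for $X_{ij}'$. Hence
  $Q_i^{\pm,l}/(1+\varrho^l)\rightharpoonup Q_i^\pm/(1+\varrho)$ in
  $L^1_{\rm loc}$.

  \medskip\noindent\textbf{The equation.}
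  We drop the index $i$ and write $h^\sharp(t,x,v)=h(t,x+tv,v)$. Along
  a further subsequence, $\beta_\eta(g^l)\rightharpoonup b_\eta$ and
  $\beta_\eta'(g^l)Q^{\pm,l}\rightharpoonup q_\eta^\pm$ for every
  $\eta$. Along almost every characteristic,
  \begin{equation}\label{eq:mild}
    b_\eta^\sharp(t)+\int_0^t(q_\eta^-)^\sharp\d\tau
    =\beta_\eta(g(0))+\int_0^t(q_\eta^+)^\sharp\d\tau .
  \end{equation}
  This formula defines $b_\eta(t)$ for every $t$, and
  $\beta_\eta(g^l(t))\rightharpoonup b_\eta(t)$. As $\eta\downarrow0$,
  $b_\eta$ increases to a representative of $g$ such that
  $g^l(t)\rightharpoonup g(t)$ for every $t$. Moreover $q_\eta^\pm$
  increases to $Q^\pm$. This is because
  $(1-\beta_\eta'(g^l))Q^{\pm,l}/(1+\varrho^l)\to0$ in $L^1_{\rm loc}$
  uniformly in $l$, by equi-integrability.

  Since $y\beta_\eta'(y)\le\beta_\eta(y)$, we have
  $q_\eta^-\le\nu b_\eta$. So $b_\eta^\sharp\exp(\int_0^t\nu^\sharp)$
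  is nondecreasing in $t$, and the same holds for
  $g^\sharp\exp(\int_0^t\nu^\sharp)$. Thus, along almost every
  characteristic, $g^\sharp$ is locally bounded and $(Q^-)^\sharp$ is
  locally integrable. Monotone convergence in \eqref{eq:mild} now gives
  (A1) for both equations.

  Finally, the bounds of Lemma \ref{lem:apriori} make $\jap vf^l(t)$
  tight in $(x,v)$, so (A2) passes to the limit. Under these bounds the
  entropies are weakly lower semicontinuous. The function $\dd$ is
  convex, lower semicontinuous and homogeneous of degree one. So
  \eqref{eq:products}, followed by $\e\to0$, shows that $\int_0^tD$ is
  at most the lower limit of the truncated dissipations. This proves
  (A3).
\end{proof}

\begin{remark}[Slow convergence]\label{rmk:slow}
  Let $G=G(x)$ be prescribed, with $H(F)<\infty$. Then $G_*'=G_*$, and
  the proof above, applied to \eqref{eq:cloud} alone, produces an
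  admissible pair. Take $B_{11}=0$, $G=\one_{\{|x|>2\}}$ and, for
  $\eta>0$,
  \[
    f_0=\one_{\{|x|<1\}}\one_{\{|v|<1/2\}}\,|v|^{-3}\big|\log|v|\big|^{-2-\eta}.
  \]
  These data satisfy \eqref{eq:data}. Up to time $t$, the particles
  with initial speed below $1/t$ stay in $\{|x|<2\}$ and do not
  collide. For $t\ge2$ their mass is $c(\log t)^{-1-\eta}$, whereas
  $\Gamma_t$ gives this ball a mass $O(t^{-3/2})$. Hence
  \eqref{eq:main} cannot hold for all admissible pairs with any
  $\alpha>1$.
\end{remark}

\end{document}
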